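\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}
\title{Exotic spheres and symplectomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a diffeomorphism of the torus $\T^{2n}$, $2n\ge 6$, supported in a disc, and let $\Sigma_f$ be its homotopy sphere. Suppose that $f$ is isotopic to a symplectomorphism of a linear symplectic form. We prove that for odd $n$ the component of $\Sigma_f$ in $bP_{2n+2}$ has odd order, and that for $n$ divisible by $4$ the $\hat a$-genus of $\Sigma_f$ vanishes. So in every even dimension $2n\geq 6$ with $2n\not\equiv4\pmod 8$, some diffeomorphism supported in a disc is not isotopic to a symplectomorphism. The same restrictions hold for compactly supported symplectomorphisms of the standard $\R^{2n}$.
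\end{abstract}
\maketitle

\section{Introduction}

This paper concerns a question which Hajduk and Tralle \cite{HT} derived from a remark of Benson and Gordon \cite{BG} on exotic tori. Let $n\ge3$, and let $\D$ be the group of compactly supported diffeomorphisms of $V=\R^{2n}$. Gluing two discs by $f\in\D$ gives a homotopy sphere $\Sigma_f$, and this identifies $\pi_0\D$ with the finite group $\Theta_{2n+1}$ \cite{Ce,KM}. We can also place $f$ in a disc of $\T^{2n}$. Its mapping torus is then $\T^{2n+1}\#\Sigma_f$. If $f$ is isotopic to a symplectomorphism, Thurston's construction makes $(\T^{2n+1}\#\Sigma_f)\times S^1$ symplectic. Call a symplectic form on a torus \emph{linear} if it is translation invariant.

\begin{problem}
Which $f\in\D$, placed in a disc of $\T^{2n}$, are isotopic to symplectomorphisms of a given linear form $\omega$?
\end{problem}

\begin{problem}
Which $f\in\D$ are isotopic in $\D$ to symplectomorphisms of the standard form $\omega_0$ on $V$?
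\end{problem}

The main theorem of \cite{HT} states that in dimensions $8k$ some $f$ is not isotopic to a symplectomorphism of the standard torus. The argument given there is that $f$ changes the homotopy class of the almost complex structure when $\hat a(\Sigma_f)\ne0$. This argument is now known to be incorrect, because $df$ is always null-homotopic by a theorem of Burghelea and Lashof \cite{BL}; see \cite{RW} and \cite[\S2.2]{CKS}. Casals, Keating and Smith \cite{CKS} realized the Kervaire sphere by a symplectomorphism of a nonstandard form on the disc, and left Problem 2 open. Recently Lou and Zhang \cite{LZ} reduced the four-dimensional analogue of Problem 1 to that of Problem 2, which Gromov \cite{Gr} had solved. Their reduction works in every dimension (Lemma 1 below). To our knowledge, no valid obstruction has been found for either problem when $2n\ge6$.

We obtain obstructions from functions without critical points. For an even integer $N$ put
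\[
U=\R^N\times\R^N,\qquad Q(\xi,\eta)=\langle\xi,\eta\rangle,\qquad \iota(\xi,\eta)=(\xi,-\eta),
\]
and write $\ell_z(x)=\langle z,x\rangle$ for $z,x\in V$. An \emph{odd family} is a continuous family of smooth functions $F_z:V\times U\to\R$, $z\in S^{2n-1}$, \emph{none of which has a critical point}, such that
\begin{equation}\label{odd}
\begin{gathered}
F_z(x,w)=\ell_z(x)+Q(w)+g_z(x)+g'_z(x,w),\\
F_{-z}(x,\iota w)=-F_z(x,w),
\end{gathered}
\end{equation}
with $g_z\in C_c^\infty(V)$ and $g'_z\in C_c^\infty(V\times U)$. Odd families form a space $\PP_N$ with base point $F^0_z=\ell_z+Q$. The group $\D$ acts on $\PP_N$ through the variable $x$. We call $f\in\D$ \emph{perfect} if, for arbitrarily large $N$, the family $F^0\circ f$ lies in the path component of $F^0$.

\begin{theorem}
If $f$ is isotopic to a symplectomorphism in the sense of Problem 1 or of Problem 2, then $f$ is perfect.
\end{theorem}

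Perfection restricts two classical invariants. The first is the $\hat a$-genus $\Theta_{8k+1}\to\Z_2$, which is onto for $k\ge1$ \cite{Hi,LM}. For the second, put $a_m=1$ for even $m$ and $a_m=2$ for odd $m$. For $m\ge 2$ the group $bP_{4m}\subset\Theta_{4m-1}$ is generated by the Milnor sphere $\Sigma_M$, and its order is an odd multiple of $a_m2^{2m-2}$ \cite{KM,Le}. By Brumfiel \cite{Br}, every $\Sigma\in\Theta_{4m-1}$ bounds a spin manifold $W$ whose decomposable Pontryagin numbers vanish, and
\[
\beta(\Sigma)=\tfrac18\sign(W)\,\Sigma_M
\]
defines a homomorphism $\Theta_{4m-1}\to bP_{4m}$ which is the identity on $bP_{4m}$.

\begin{theorem}
Let $f$ be perfect. If $2n=4m-2$, then $\beta(\Sigma_f)$ has odd order. If $2n=8k$, then $\hat a(\Sigma_f)=0$.
\end{theorem}

Together these give our main result.

\begin{theorem}
Let $2n\ge6$, and let $f\in\D$ satisfy one of the following:
\begin{enumerate}
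\item[(i)] $2n=4m-2$ and $\beta(\Sigma_f)$ has even order;
\item[(ii)] $2n=8k$ and $\hat a(\Sigma_f)\ne0$.
\end{enumerate}
Then $f$, placed in a disc of $\T^{2n}$, is not isotopic to a symplectomorphism of any linear form. Nor is it isotopic in $\D$ to a symplectomorphism of $(\R^{2n},\omega_0)$. Such $f$ exist whenever $2n\not\equiv4\pmod8$.
\end{theorem}

Case (ii) supplies a proof of the statement of \cite{HT}. Case (i) adds the dimensions $6,10,14,\dots$, in which it excludes all but a fraction $1/(a_m2^{2m-2})$ of the isotopy classes. For example, it excludes $21$ of the $28$ classes for $\T^6$, and $961$ of the $992$ classes for $\T^{10}$. We do not prove that every nontrivial class is excluded; the open cases are discussed at the end.

\begin{corollary}
In dimension $4m-2\ge6$, the forms $f^*\omega$, $f\in\D$, on the torus fall into at least $a_m2^{2m-2}$ isotopy classes. In dimension $8k$ they fall into at least two. All of them are cohomologous, and homotopic through nondegenerate forms. The same lower bounds hold for the number of path components of the space of symplectic forms on $\R^{2n}$ which are standard at infinity.
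\end{corollary}

Our notion of perfection is a stabilized version of the \emph{Morse perfection} of Weiss \cite{We}. The discovery that odd families of functions obstruct spheres of even order in $bP_{4m}$ is his; see also \cite[\S6]{WW}. The first half of Theorem 2 is a stable counterpart of his theorem. We prove it directly, using Witten's deformation of the de Rham complex \cite{Wi}. Theorem 1 uses the broken trajectories of Chaperon \cite{Ch}. For earlier uses of generating functions together with pseudoisotopy theory, in the study of Lagrangian submanifolds, see \cite{EG,CP}.

Section 2 collects the lemmas needed for Theorem 1, which is proved in Section 3. Section 4 contains the index computation, and Section 5 deduces Theorems 2 and 3 from it.

\section{Preparations for the proof of Theorem 1}

Throughout, compact families of compactly supported functions or diffeomorphisms are continuous in the $C^\infty$ topology and have supports in a common compact set.

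\subsection{From the torus to Euclidean space}
The following lemma and the idea of its proof are due to Lou and Zhang \cite[Lemma 2.3]{LZ}.

\begin{lemma}
Suppose that $f\in\D$, placed in a disc of $\T^{2n}$, is isotopic to a symplectomorphism of a linear form $\omega$. Then $f$ is isotopic in $\D$ to a symplectomorphism of $(V,\omega)$.
\end{lemma}

\begin{proof}
Write $\Omega\sim\Omega'$ if two forms are related by a compactly supported isotopy. The hypothesis and the conclusion both read $f^*\omega\sim\omega$. We unwrap one circle at a time. So let $X=\R^j\times\T^{2n-j-1}$, let $f$ be supported in a small ball in $X\times(0,1)$, and assume that $f^*\omega=k_1^*\omega$ for a compactly supported isotopy $k_t$ of $X\times\R/\Z$ with $k_0=\mathrm{id}$. We show that $f^*\omega\sim\omega$ on $X\times\R$.

Lift $k_t$ to $X\times\R$. The lift changes the last coordinate $s$ by less than some $R$. Choose a function $\rho(s)$ equal to $1$ for $s\ge-R$ and to $0$ for $s\le-R-1$. For $l=0,1$, multiply the vector field of the lifted isotopy by $\rho(s)\rho(l-s)$, and let $\Omega_l\sim\omega$ be the pull-back of $\omega$ by the resulting time-one map. This map agrees with the lift of $k_1$ near $X\times[0,l]$. On $\{s\le0\}$ it does not depend on $l$, and on $\{s\ge l\}$ it depends on $l$ only by translation. Hence
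\[
\Omega_0=\omega+\zeta^-+\zeta^+_0,\qquad \Omega_1=f^*(\omega+\zeta^-+\zeta^+_1).
\]
Here $\zeta^-$ and $\zeta^+_0$ are closed forms with compact supports in $\{s<0\}$ and $\{s>0\}$ respectively, and $\zeta^+_t$ is the translate of $\zeta_0^+$ by $t$.

The forms $\omega+\zeta^-+\zeta_t^+$, $0\le t\le1$, are symplectic, since $\omega$ is translation invariant and the two supports stay disjoint. Their $t$-derivative has the compactly supported primitive $-i_{\partial_s}\zeta_t^+$. Moser's argument now gives $\omega\sim\Omega_1\sim f^*\Omega_0\sim f^*\omega$.
\end{proof}

\subsection{Cutting off}
Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\kappa_R(w)=\kappa(|w|/R)$. This function on $U$ is $\iota$-invariant.

\begin{lemma}
Consider any family of functions $\ell_z+Q+g$ on $V\times U$ without critical points, such that $g$ and $\partial_wg$ are uniformly bounded. If $R$ is large, none of the functions
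\[
\ell_z+Q+\big(t+(1-t)\kappa_R\big)g,\qquad 0\le t\le1,
\]
has a critical point.
\end{lemma}

\begin{proof}
Nothing changes for $|w|<R$. For $|w|\ge R$ we have $|\nabla Q|=|w|\ge R$, while the $w$-derivative of the last term is bounded independently of $R\ge1$.
\end{proof}

\subsection{Generating functions}
Identify $V$ with $\mathbb C^n$, so that $\omega_0(u,v)=\langle iu,v\rangle$. A function $S:V\to\R$ \emph{generates} a map $\psi$ if
\[
x'=\psi(x)\iff x'-x=i\,\nabla S\Big(\frac{x+x'}2\Big).
\]
In that case $-S$ generates $\psi^{-1}$. The translation $\tau_z(x)=x+iz$ is generated by $\ell_z$.

A symplectomorphism which is uniformly $C^1$-close to the identity has a generating function, unique up to a constant. Indeed, the map $(x,x')\mapsto\big((x+x')/2,-i(x'-x)\big)$ takes its graph to a Lagrangian section of $T^*V$.

Let $k$ be odd. For $(x_j)_{j\in\Z/k}\in V^k$ put
\[
m_j=\frac{x_j+x_{j+1}}2,\qquad q=\frac12\sum_j\omega_0(x_{j+1},x_j).
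\]
The \emph{reversal} replaces $x_j$ by $x_{2-j}$. It replaces $m_j$ by $m_{k+1-j}$ and $q$ by $-q$.

\begin{lemma}
\textup{(a)} If $S_j$ generates $\psi_j$, then the critical points of $\sum_jS_j(m_j)+q$ correspond to the fixed points of $\psi_k\circ\dots\circ\psi_1$.

\textup{(b)} The form $q$ is invariant under simultaneous translation of all $x_j$. The subspace $\{\sum x_j=0\}$ can be identified linearly with $U$, for $N=n(k-1)$, so that $q$ becomes $Q$ and the reversal becomes $\iota$.
\end{lemma}

\begin{proof}
Since $k$ is odd, the $m_j$ are linear coordinates on $V^k$. We have
\[
dq=\frac12\sum_j\omega_0(x_{j+1}-x_{j-1},dx_j)=\sum_j\langle i(x_{j+1}-x_j),dm_j\rangle .
\]
So the critical point equations are $x_{j+1}-x_j=i\nabla S_j(m_j)$, which proves (a). The formula also shows that the kernel of $q$ consists of the constant sequences. Thus $q$ is nondegenerate on $\{\sum x_j=0\}$. The two eigenspaces of the reversal on this subspace are $q$-isotropic, and hence dual to each other. This proves (b).
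\end{proof}

\section{Proof of Theorem 1}

Perfection depends only on the class of $f$ in $\pi_0\D$, and the perfect classes for a given $N$ form a subgroup. Conjugation by a linear map changes this class at most by a sign. By Lemma 1 it is therefore enough to prove that a compactly supported symplectomorphism $\phi$ of $(V,\omega_0)$ is perfect.

The idea is that $\phi^{-1}\tau_z\phi$ has no fixed point for $z\ne0$. For small $z$ its generating function is close to $\ell_z\circ\phi$. For large $z$ it can be deformed to a translation without creating fixed points.

Choose $\varepsilon>0$ so that $\phi^{-1}\tau_z\phi$ has a generating function $S_z$ for $|z|\le\varepsilon$. Normalize it so that $S_z-\ell_z$ has compact support. Then $S_z$ is smooth in $z$, and $S_{-z}=-S_z$. From now on $|z|=1$. The flow $b\mapsto\phi^{-1}\tau_{bz}\phi$ has vector field $i\nabla(\ell_z\circ\phi)$. Therefore
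\[
S_{bz}=b\,(\ell_z+G_{b,z}),\qquad G_{0,z}=\ell_z\circ\phi-\ell_z,\qquad G_{b,-z}=-G_{b,z},
\]
where $G_{b,z}(x)$ is smooth in all variables for $0\le b\le\varepsilon$ and has compact support.

Put $\delta=\sup|\phi(x)-x|$. Choose any odd integer $K$ with $K\varepsilon>2\delta$, and let $k=3K$. Let $(a,b)$ run along the broken line
\[
(0,0)\longrightarrow(0,\varepsilon)\longrightarrow(\varepsilon,0),
\]
for the moment omitting its initial point. Put $\mu=K(2a+b)>0$ and
\[
\chi=(\tau_{az})^K\,(\phi^{-1}\tau_{bz}\phi)^K\,(\tau_{az})^K .
\]
On the first segment, $\chi$ is conjugate to a nonzero translation. On the second, $|\chi(x)-x-i\mu z|\le2\delta<\mu$ for all $x$. So $\chi$ never has a fixed point.

Let $c_j=b$ for $K<j\le2K$, and $c_j=a$ for the other $j\in\{1,\dots,k\}$. By Lemma 3(a), the function
\[
\Phi_z=\sum_{j=1}^kc_j\ell_z(m_j)+b\sum_{K<j\le2K}G_{b,z}(m_j)+q
\]
has no critical point on $V^k$. Since $c_j=c_{k+1-j}$, the reversal takes $\Phi_{-z}$ to $-\Phi_z$.

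Regard $U$ as the space of sequences $(w_j)$ with sum zero, as in Lemma 3(b), and substitute
\[
x_j=x+\sqrt\mu\,\Big(w_j-\sum_{l=1}^k\frac{c_l}{\mu}\cdot\frac{w_l+w_{l+1}}2\Big).
\]
This is a linear isomorphism $V\times U\to V^k$ which carries $\iota$ to the reversal. It gives $\sum c_jm_j=\mu x$ and $q=\mu Q(w)$. Hence
\begin{equation}\label{path}
\mu^{-1}\Phi_z=\ell_z(x)+Q(w)+g,\qquad g=\frac b\mu\sum_{K<j\le2K}G_{b,z}(m_j).
\end{equation}

At $(a,b)=(\varepsilon,0)$ this function is $F_z^0$. On the first segment $b/\mu=1/K$, and $m_j\to x$ as $b\to0$. So the path \eqref{path} extends continuously to the initial point, where it equals $\ell_z\circ\phi+Q$. This function has no critical point either.

Along the whole path, $g$ and $\partial_wg$ are uniformly bounded. For each $R$, the functions $\kappa_Rg$ are supported in a common compact set. By Lemma 2, replacing $g$ by $\kappa_Rg$ for large $R$ gives a path in $\PP_N$ ending at $F^0$. The homotopy in the same lemma joins its initial point to $F^0\circ\phi$ within $\PP_N$. Finally, $N=n(3K-1)$ is even and can be made arbitrarily large.\qed

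\section{The $\hat a$-genus and the index of an odd family}

\subsection{Perfect bundles}
Let $B$ be a finite connected complex. A \emph{perfect bundle} over $B$ is a principal $\D$-bundle together with a section of the associated bundle with fibre $\PP_N$.

Choose a cube $C\subset V$ whose interior contains the supports of all transition functions and the $x$-supports of all functions $g,g'$ occurring in \eqref{odd}. Embed $C$ in a large flat torus $\T=V/c\Z^{2n}$. We obtain a torus bundle $p:E\to B$ which contains $B\times(\T\setminus C)$. Give its vertical tangent bundle $\mathcal T$ a metric and a spin structure which are the standard ones on this subset. The spin structure exists because the pair $(E,B\times(\T\setminus C))$ has no cohomology in degree two.

Fix a nontrivial flat Euclidean line bundle on $\T$. It is trivial on $C$, so it defines a flat line bundle $L$ on $E$. Put
\[
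\hat a(E/B)=p_!(L)\in KO^{-2n}(B),
\]
where $p_!$ is the Gysin map. This is the index of the fibrewise Dirac operator for the spin structure twisted by $L$.

\begin{proposition}
For a perfect bundle, $\hat a(E/B)$ has finite odd order.
\end{proposition}

We use equivariant $KO$-theory with compact supports for the group $G=\Z_4$. Let $\sigma$ be its one-dimensional real sign representation. If $\mathcal E$ is a spin bundle of even rank with trivial action, then $\mathcal E\sigma=\mathcal E\otimes\sigma$ is a $G$-spin bundle: the generator acts by the volume element of the spin group, whose order divides $4$. A $G$-spin bundle has a Thom class $u(\cdot)$, and the Thom isomorphism holds \cite{A2}. We let $G$ act on $U$ by $\iota$, so that $U=\R^N\oplus\R^N\sigma$.

Suppose that a fibrewise equivariant map between two such bundles of equal rank is defined near the zero section and vanishes exactly on it. Then it pulls back the Thom class of the target to a multiple of the Thom class of the source. The multiplier, an element of $KO_G$ of the base, will be called its \emph{degree}.

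\subsection{The degree of the secant map}
By the Alexander trick there is a fibrewise homeomorphism $h:E\to B\times\T$ which is the identity on $B\times(\T\setminus C)$. For $y\in E$ and small $v\in\mathcal T_y$, define elements of $V$ by
\[
h_y(v)=h(\exp_yv)-h(y),\qquad s_y(v)=\tfrac12\big(h_y(v)-h_y(-v)\big).
\]
Both vanish only at $v=0$. The maps $h_y$ have a degree $\deg h\in KO(E)$. The maps $s_y$ are odd, so they form an equivariant map $s$ from $\mathcal T\sigma$ to the trivial bundle $V\sigma$, with $\deg s\in KO_G(E)$.

The class $\deg h$ restricts to $1$ away from the cube. Thus $\deg h=1+\nu$, with $\nu$ coming from
\[
KO(B\times\operatorname{int}C)=\widetilde{KO}(B_+\wedge S^{2n}).
\]
We use the same letter for an element of this group and for its image in $KO(E)$. All products in this group vanish, so the exterior square $\lambda^2$ is additive on it.

\begin{lemma}
$\deg s=1-\lambda^2\nu+\sigma\,(\nu+\lambda^2\nu)$.
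\end{lemma}

\begin{proof}
After adding a trivial summand, we may assume that the ranks are divisible by $8$. The bundle $\mathcal T\oplus\mathcal T$, with $G$ exchanging the summands, is identified with $\mathcal T\oplus\mathcal T\sigma$ by writing its elements as $(v+e,v-e)$. In these coordinates, $h_y\times h_y$ is the value at $t=1$ of the equivariant homotopy
\[
(v,e)\longmapsto\Big(\frac{h_y(v+te)+h_y(v-te)}2,\ \frac{h_y(tv+e)-h_y(tv-e)}2\Big).
\]
Its value at $t=0$ is $h_y\times s_y$. Since $h_y$ is injective, the second component vanishes only if $e=0$, and then the first vanishes only if $v=0$. Hence $\deg(h\times h)=\deg h\cdot\deg s$.

Now use the squaring operation $P(\alpha)=\alpha^2+(\sigma-1)\lambda^2\alpha$, given by the tensor square with its exchange action \cite{A1}. The graded tensor square of the spinor module of $\mathcal E$ is the spinor module of $\mathcal E\oplus\mathcal E$. So the external square of $\alpha\,u(\mathcal E)$ is $P(\alpha)\,u(\mathcal E\oplus\mathcal E\sigma)$, up to a factor $\sigma$ which depends only on the rank. By naturality,
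\[
\deg(h\times h)=P(1+\nu)=1+2\nu+(\sigma-1)(\nu+\lambda^2\nu).
\]
Multiplying by $(1+\nu)^{-1}=1-\nu$ proves the lemma.
\end{proof}

\subsection{The gradient of an odd family}
For $|z|=1$, the fibrewise differential $dF_z$ extends to $E\times U$ by $d\ell_z+dQ$ outside the cube. Define fibrewise closed one-forms, parametrized by all of $V$, by
\[
\theta_{\rho z}=\rho\,(dF_z-dQ)+\max(1,\rho)\,dQ,\qquad \rho\ge0,\quad|z|=1.
\]
Using the metric, regard $\theta$ as a section of $(\mathcal T\oplus U)\sigma$ over
\[
M=E\times U\times V\sigma .
\]
It is equivariant by \eqref{odd}. Since the $F_z$ have no critical points, $|dF_z|\ge c_0$ for some $c_0>0$. It follows that
\begin{equation}\label{growth}
|\theta|\ \text{is proper on }M,\qquad|\nabla\theta|\le\mathrm{const}\,(1+|\theta|),
\end{equation}
where $\nabla$ differentiates along the fibres $E_b\times U$.

Write $Jw=\nabla Q(w)$, so that $J(\xi,\eta)=(\eta,\xi)$. The map $(w,z)\mapsto(z,Jw)$ is a linear $G$-isomorphism $U\oplus V\sigma\to(V\oplus U)\sigma$. Let $u'$ be the Thom class of $U\oplus V\sigma$ obtained by pull-back along it.

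\begin{lemma}
$\deg s\cdot\theta^*u\big((\mathcal T\oplus U)\sigma\big)=u'$ in $KO_G^*(M)$.
\end{lemma}

\begin{proof}
Both sides can be computed on the set $|z|\le1$, relative to $|z|=1$. For small $t>0$, the left side is the pull-back of the Thom class of $(V\oplus U)\sigma$ by
\[
A=(s\times\mathrm{id}_U)(t\theta).
\]
So it suffices to join $A$ to $(z,Jw)$ by an equivariant homotopy with two properties:
\begin{enumerate}
\item[(a)] it has no zeros with $|z|=1$;
\item[(b)] for $w$ outside a fixed ball, its $U$-component is a positive multiple of $Jw$.
\end{enumerate}
Condition (b) is convex, so we need only construct the homotopy for $|z|=1$.

Pass to the universal covers of the fibres. All maps to $V\times U$ appearing in the homotopy will be invariant under deck transformations. On the cover, $dF_z$ has a primitive, again denoted $F_z$, and $h\times\mathrm{id}_U$ lifts to a homeomorphism $H$ onto $V\times U$. The difference $F_z-F_z^0\circ H$ is uniformly bounded. The gradient flow $\varphi^z_t$ of $F_z$ is complete, and $\iota\varphi_t^z=\varphi^{-z}_{-t}\iota$. For a point $o=(y,w)$ and $t>0$ put
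\[
o_\pm=H(\varphi^z_{\pm t}(o)),\qquad\Delta_t(o,z)=\tfrac12(o_+-o_-).
\]
The map $\Delta_t$ is equivariant. It has no zeros, because $F_z$ increases strictly along the flow and $H$ is injective. If $t$ stays bounded and $|w|$ is large, the $U$-component of the flow is $e^{tJ}w$. The $U$-component of $\Delta_t$ is then $(\sinh t)Jw$.

\emph{Small $t$.} Replacing the flow line through $o$ by the geodesic with the same initial velocity turns $\Delta_t$ into $A$. Interpolate linearly between these two curves in normal coordinates at $o$. All the intermediate curves have the same nonzero initial velocity. So their values at $t$ and $-t$ are distinct for small $t$, uniformly for bounded $w$. For large $w$, the $U$-component of their difference is a positive multiple of $Jw$. This joins $A$ to $\Delta_t$.

\emph{Large $t$.} Along the flow from time $-t$ to time $t$, the function $F_z$ increases by at least $2tc_0^2$. Fix $t$ so large that $F_z^0(o_+)>F_z^0(o_-)$ everywhere. Let $\bar w$ be the $U$-component of $(o_++o_-)/2$. Since $F^0_z$ is a polynomial of degree two,
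\[
0<F_z^0(o_+)-F_z^0(o_-)=2\big\langle(z,J\bar w),\Delta_t\big\rangle .
\]
Hence the linear homotopy from $\Delta_t$ to $(z,J\bar w)$ has no zeros. Neither has the linear homotopy from $(z,J\bar w)$ to $(z,Jw)$, as $z\ne0$. Both are equivariant. Both satisfy (b), because $\bar w=(\cosh t)w$ for large $w$.
\end{proof}

\subsection{Witten operators}
On the $L$-valued differential forms of a fibre $E_b\times U$, graded by parity, consider
\[
D_\theta=d+d^*+\hat c(\theta),\qquad \hat c(v)=v\wedge{}+i_v .
\]
These operators form a family parametrized by $(b,z)\in B\times V$.

Let $\Gamma$ be the product of the $\hat c(e_j)$ over an oriented orthonormal frame. The fibres have even dimension, so $\Gamma$ preserves parity, commutes with $d+d^*$, anticommutes with each $\hat c(v)$, and satisfies $\Gamma^2=\pm1$. It commutes with $\iota^*$, as $N$ is even. Since $\iota^*\theta_z=-\theta_{-z}$, we get
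\[
\Gamma\iota^*\,D_{\theta_z}=D_{\theta_{-z}}\,\Gamma\iota^* .
\]
Thus $\Gamma\iota^*$ makes $D_\theta$ a real $G$-equivariant family over $B\times V\sigma$.

We use the index theorem for real equivariant families in its form for Dirac operators with a potential. Let $\pi:M\to Y$ be a bundle of complete spin manifolds, and let $\Psi$ be an odd self-adjoint endomorphism of a graded coefficient bundle $\mathcal E$. Suppose that $\Psi^2=|\Psi|^2$ and that $\Psi$ satisfies \eqref{growth}. Then the operators $D_{\mathcal E}+\Psi$ have compact resolvent and are invertible outside a compact subset of $Y$, and
\[
\operatorname{Ind}(D_{\mathcal E}+\Psi)=\pi_![\mathcal E,\Psi].
\]
Indeed, the sum represents the Kasparov product of $[\mathcal E,\Psi]$ with the fibrewise Dirac class \cite{Ku,KL}, and this product is the Gysin map \cite{AS}.

In our case the exterior algebra is the tensor product, over the Clifford algebra, of the spinor bundle and its dual \cite{LM}. The operator $d+d^*$ is the Dirac operator with coefficients in the second factor. On that factor, $\hat c$ is Clifford multiplication and $\Gamma$ is the volume element, that is, a spin lift of $-1$. So the second factor with the potential $\hat c(\theta)$ represents $\theta^*u((\mathcal T\oplus U)\sigma)$. Up to a unit $\pm1$ or $\pm\sigma$ depending on conventions, we obtain
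\begin{equation}\label{index}
\operatorname{Ind}D_\theta=\pi_!\Big(L\cdot\theta^*u\big((\mathcal T\oplus U)\sigma\big)\Big)\in KO_G(B\times V\sigma).
\end{equation}

\begin{lemma}
Every operator $D_\theta$ in the family is invertible.
\end{lemma}

\begin{proof}
The form $\theta$ is closed, so $d_\theta=d+\theta\wedge{}$ is a differential, and $D_\theta=d_\theta+d_\theta^*$. As the fibre is complete, the kernel of $D_\theta$ is the reduced $L^2$-cohomology of $d_\theta$.

Identify $E_b$ with $\T$ by a bundle chart. Then $\theta=\alpha+a\,dQ+dg$, where $\alpha$ is a constant form on $\T$, $a\ge1$, and $g$ is bounded. The $L^2$-cohomology is unchanged if we replace the metric by the flat one and conjugate by $e^g$. So we may assume that the metric is flat and $g=0$. Then $D_\theta^2$ is the sum of $\Delta_{\T}+|\alpha|^2$ and a nonnegative operator on $U$. The Laplacian $\Delta_\T$ on $L$-valued forms is strictly positive, since $L$ has no parallel section. Thus the kernel is zero, and the resolvent is compact.
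\end{proof}

\subsection{Proof of Proposition 1}
By Lemma 6 the index \eqref{index} vanishes. Lemma 5 and the Thom isomorphism turn this into
\[
p_!\big(L\cdot(\deg s)^{-1}\big)=0\quad\text{in }KO_G^{-2n}(B).
\]
By Lemma 4, $(\deg s)^{-1}=1+\lambda^2\nu-\sigma(\nu+\lambda^2\nu)$.

On classes coming from $\widetilde{KO}(B_+\wedge S^{2n})$, the map $p_!(L\,\cdot\,)$ is the suspension isomorphism onto $KO^{-2n}(B)$. Indeed, it is $KO^*(B)$-linear and takes the Thom class of a constant section to $1$. We identify the two groups in this way. Since $G$ acts trivially on $B$, the coefficients of $1$ and $\sigma$ vanish separately:
\[
\hat a(E/B)+\lambda^2\nu=0,\qquad\nu+\lambda^2\nu=0 .
\]
Thus $\hat a(E/B)=\nu$, and it remains to show that the kernel of $1+\lambda^2$ consists of elements of odd order.

On $\widetilde{KO}(S^{4j})=\Z$, the Adams operation $\psi^2=-2\lambda^2$ is multiplication by $4^j$. So $1+\lambda^2$ is multiplication by the odd number $1-2^{2j-1}$. For $j\ge1$, the groups $\widetilde{KO}(S^{8j+1})$ and $\widetilde{KO}(S^{8j+2})$ have order two and are generated by pull-backs from $S^{8j}$. Hence $\lambda^2$ vanishes on them. Therefore $1+\lambda^2$ is bijective on $\widetilde{KO}(S^l)\otimes\Z_{(2)}$ for all $l\ge3$. By induction on the cells of $B$ and the five lemma, it is bijective on $\widetilde{KO}(B_+\wedge S^{l})\otimes\Z_{(2)}$ for all $l\ge4$.\qed

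\section{Proofs of Theorems 2 and 3}

For odd $n$ the index of a bundle over the circle carries no information. The next lemma allows us to extend a perfect bundle from the circle to a Moore space.

\begin{lemma}
For large $N$, every element of $\pi_1(\PP_N,F^0)$ has finite order.
\end{lemma}

\begin{proof}
The space $\PP_N$ is the space of sections of a bundle over $\R P^{2n-1}$. Its fibre $\mathcal F$ consists of the functions $\ell_z+Q+g+g'$ without critical points, for one fixed $z$. By Lemma 2, the subspace of $\mathcal F$ on which $g=0$ is weakly equivalent to $\mathcal F$. The change of variables $x\mapsto x+Q(w)z$ identifies this subspace with the space of functions on $\R^{2n+2N}$ which have no critical points and equal a fixed linear function at infinity. By Cerf \cite{Ce}, the latter is weakly equivalent to the pseudoisotopy space $\mathcal C(D^{2n+2N-1})$.

For $d$ large compared with $j$, one has $\pi_j\mathcal C(D^d)\otimes\mathbb Q\cong K_{j+2}(\Z)\otimes\mathbb Q$, and this group is zero unless $j\equiv3\pmod4$. This is the theorem of Waldhausen and Borel, combined with Igusa's stability theorem; see \cite{FH,Ig,WJR}. In particular $\pi_1\mathcal F$ and $\pi_{2n}\mathcal F$ are torsion groups for large $N$.

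By obstruction theory, $\pi_1\PP_N$ has a finite normal series whose factors are subquotients of the groups $H^i(\R P^{2n-1};\pi_{i+1}\mathcal F)$, with local coefficients. For $i=0$ and $i=2n-1$ these are torsion by the preceding paragraph. For the other $i$ they are annihilated by $2$, by the transfer for $S^{2n-1}\to\R P^{2n-1}$.
\end{proof}

\subsection*{Proof of Theorem 2}
Let $\mathcal B$ be the homotopy quotient of $\PP_N$ by $\D$. A map $B\to\mathcal B$ gives a perfect bundle over $B$, and there is an exact sequence
\[
\pi_1\PP_N\longrightarrow\pi_1\mathcal B\longrightarrow\pi_0\D\longrightarrow\pi_0\PP_N .
\]
Since $f$ is perfect, its class lifts to an element $\tilde f\in\pi_1\mathcal B$, with $N$ as large as we wish. This element is a perfect bundle over $S^1$ with total space $\T^{2n+1}\#\Sigma_f$.

\emph{The case $2n=8k$.} The group $KO^{-8k}(S^1)=\Z\oplus\Z_2$ has no nonzero element of odd order, so $\hat a(E/S^1)=0$ by Proposition 1. Integrating over the circle gives $\hat a(\T^{2n+1}\#\Sigma_f)=0$ for some spin structure. The $\hat a$-genus is additive under connected sum, and it vanishes for every spin structure on a torus of dimension greater than two. Hence $\hat a(\Sigma_f)=0$.

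\emph{The case $2n=4m-2$.} By Lemma 7 and the finiteness of $\pi_0\D$, we have $\tilde f^{\,r}=1$ for some $r\ge2$. So our perfect bundle extends over $B=S^1\cup_re^2$.

Let $Y$ be the sphere $S^2$ with $r$ open discs removed, with the spin structure of $S^2$. There is a map $Y\to B$ taking each oriented boundary circle identically to $S^1$. It defines a spin bordism class $[Y]\in\Omega_2^{\mathrm{Spin}}(B;\Z_r)$. The pulled-back torus bundle $E_Y$ has $r$ boundary components, each a copy of $\T^{2n+1}\#\Sigma_f$. Let $W$ be a spin manifold bounding $\Sigma_f$ whose decomposable Pontryagin numbers vanish. Fill each boundary component of $E_Y$ with a copy of the boundary connected sum $(D^2\times\T)\natural W$. We obtain a closed spin $4m$-manifold $X$ which is spin bordant to $E_Y$ as a $\Z_r$-manifold. Therefore
\[
\big\langle\hat a(E/B),[Y]\big\rangle=\hat A(X)/a_m\quad\text{in }KO_{4m}(\mathrm{pt};\Z_r)=\Z_r .
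\]
By Proposition 1, some odd multiple of $\hat A(X)$ is divisible by $a_mr$.

By the Alexander trick, $X$ is homeomorphic to the connected sum of $S^2\times\T$ and $r$ equally oriented copies of $W\cup\operatorname{cone}(\Sigma_f)$. Thus $\sign X=\pm r\sign W$. Moreover, the decomposable Pontryagin numbers of $X$ vanish, by the topological invariance of rational Pontryagin classes. Comparing the coefficients of $p_m$ in the $L$-genus and the $\hat A$-genus gives
\[
\pm r\sign W=\sign X=-2^{2m+1}(2^{2m-1}-1)\,\hat A(X).
\]
Hence $\frac18\sign W$ is divisible by $a_m2^{2m-2}$. This is the largest power of two dividing the order of $bP_{4m}$, so $\beta(\Sigma_f)$ has odd order.\qed

\subsection*{Proof of Theorem 3}
An element $f$ satisfying (i) or (ii) is not perfect by Theorem 2. By Theorem 1 it is not isotopic to a symplectomorphism in either sense. In dimension $4m-2$, condition (i) holds for $\Sigma_f=\Sigma_M$. In dimension $8k$, condition (ii) holds for some $f$ because $\hat a$ is onto.\qed

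\subsection*{Proof of Corollary 1}
If $f_1^*\omega$ and $f_2^*\omega$ are joined by a path of cohomologous symplectic forms, Moser's theorem shows that $f_1f_2^{-1}$ is isotopic to a symplectomorphism. So the isotopy class of $f^*\omega$ determines the $2$-primary part of $\beta(\Sigma_f)$ in dimension $4m-2$, and $\hat a(\Sigma_f)$ in dimension $8k$. On $\R^{2n}$ the same argument applies to every path of symplectic forms standard at infinity, because $H^2_c(\R^{2n})=0$. Finally, $f^*\omega$ is cohomologous to $\omega$ because $f$ is homotopic to the identity. It is homotopic to $\omega$ through nondegenerate forms because $df$ is null-homotopic \cite{BL}.\qed

\begin{remark}
One would like to know whether every $f$ with $\Sigma_f$ exotic is excluded. Our argument does not decide this. It gives no restriction when $2n\equiv4\pmod8$, and it detects neither the Kervaire sphere nor spheres of odd order. In dimension $6$, the classes realized by symplectomorphisms form either the trivial subgroup or the subgroup $\Z_7$ of $\Theta_7=\Z_{28}$. In dimension $10$ they form either the trivial subgroup or $\Z_{31}$. Forms on the torus which are not diffeomorphic to linear ones are also outside the reach of our method, as is the existence of symplectic structures on exotic tori.
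\end{remark}

\end{document}
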